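\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pO}{\partial\Omega}
\newcommand{\gS}{\gamma_{\mathrm S}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}

\title{The Quantum Sabine Law in Ergodic Rooms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Sabine's law for the eigenvalues of the wave equation with an absorbing boundary condition. If the billiard in a piecewise smooth domain is ergodic, then the decay rates of a density one set of modes converge to Sabine's constant, a multiple of the total absorption of the walls divided by the volume. This confirms, for absorbing walls, a prediction of Nonnenmacher and Schenck. The domain need not be convex and the reflection coefficient may vanish. The main step uses no dynamics: for every Lipschitz domain of dimension at least three and every bounded absorption, the eigenvalues obey Weyl's law and their mean decay rate is Sabine's constant. It follows that boundary damping cannot stabilize waves at a rate exceeding an explicit multiple of area over volume.
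\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the decay of waves in a bounded region whose walls absorb energy. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz domain with outward normal $\nu$, and let $0\le a\in L^\infty(\pO)$. We call $(\Omega,a)$ a \emph{room}. The equation
\begin{equation}\label{e:wave}
(\partial_t^2-\Delta)u=0\ \text{ in }\Omega,\qquad \partial_\nu u+a\,\partial_tu=0\ \text{ on }\pO
\end{equation}
is the basic model of room acoustics and of boundary stabilization \cite{BLR}. Its modes $e^{-i\lambda t}u(x)$ solve
\begin{equation}\label{e:eig}
(-\Delta-\lambda^2)u=0\ \text{ in }\Omega,\qquad \partial_\nu u-i\lambda au=0\ \text{ on }\pO .
\end{equation}
The eigenvalues $\lambda$ form a discrete subset of $\{\Im\lambda\le0\}$, symmetric about the imaginary axis. We count them with algebraic multiplicity and write
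$$\Lambda(r):=\{\lambda:\ \Re\lambda>0,\ |\lambda|\le r\},\qquad \la F\ra_r:=\frac1{\#\Lambda(r)}\sum_{\lambda\in\Lambda(r)}F(\lambda).$$

Ray optics suggests what the decay rates $|\Im\lambda|$ should be. A wave packet that meets the wall at $x$, in a direction with tangential part $\xi$, is multiplied by
$$\cR(x,\xi):=\frac{\sqrt{1-|\xi|^2}-a(x)}{\sqrt{1-|\xi|^2}+a(x)}.$$
Suppose that the billiard trajectory of $\rho\in\Omega\times S^{d-1}$ has reflections $(x_k,\xi_k)$ at times $t_k$. The amplitude at time $T$ is then $e^{-D_T(\rho)}$, where
\begin{equation}\label{e:DT}
D_T(\rho):=\sum_{0<t_k\le T}\log\frac1{|\cR(x_k,\xi_k)|}.
\end{equation}
On an equidistributed trajectory one expects $D_T/T$ to converge to
\begin{equation}\label{e:sabine}
\gS:=\frac1{d\,\omega_d|\Omega|}\int_{\pO}\int_{|\xi|<1}\log\frac1{|\cR(x,\xi)|}\,d\xi\,dS(x),
\end{equation}
where $\omega_d$ is the volume of the unit ball. For $d=3$ this says that energy decays at the rate $2\gS=\mathcal A/(4|\Omega|)$, where $\mathcal A$ is the integral over the walls of the angular mean of $-\log|\cR|^2$. This is Sabine's formula \cite{Sa}, in the logarithmic form of Eyring and Millington. Its striking feature is that the shape of the room does not enter.

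Galkowski \cite{Ga} proved a quantum Sabine law for \eqref{e:eig} and for several transmission problems; for \eqref{e:eig} see also Koch--Tataru \cite{KT}. For smooth strictly convex $\Omega$ and smooth $a>0$, it places the decay rates of the large eigenvalues in logarithmic regions between the extreme long time values of $D_T/T$. It says where eigenvalues cannot be. It does not say how many there are, or whether $\gS$ is visible in the spectrum. Moreover, smooth strictly convex planar billiards are never ergodic \cite{La}. We address these questions here, and we begin with two consequences of our general results.

\subsection{Ergodic rooms}
For $d\ge3$ we call a room \emph{piecewise smooth} if $\pO$ is $C^\infty$ outside a closed set of surface measure zero and $a$ is continuous at almost every point. For $d=2$ we ask that $\pO$ be a finite union of compact embedded $C^\infty$ arcs with disjoint interiors, and that $a$ be Lipschitz on the interior of each arc. Put $c_\Omega:=(2\pi)^{-d}\omega_d|\Omega|$.

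\begin{theorem}\label{t:erg}
Let $(\Omega,a)$ be a piecewise smooth room whose billiard flow is ergodic. Then, as $r\to\infty$,
$$\#\Lambda(r)\sim c_\Omega r^d,\qquad \big\la\,|\Im\lambda+\gS|\,\big\ra_r\to0 .$$
In particular, for each $\e>0$ all but $o(r^d)$ elements of $\Lambda(r)$ satisfy $|\Im\lambda+\gS|<\e$.
\end{theorem}

The theorem applies to the stadium \cite{Bu}, to Sinai billiards \cite{Sin} and to generic polygons \cite{KMS}, with absorbing panels of any strength placed on any finite set of arcs.

For smooth interior damping on a closed manifold, the corresponding theorem is due to Sj\"ostrand \cite{Sj}, with refinements in \cite{An,Go}. Nonnenmacher and Schenck \cite{NS,Sc} obtained it for damped quantum maps whose damping factor is bounded below. They predicted in \cite{NS} that the same clustering occurs in chaotic cavities which lose energy at the boundary. Theorem \ref{t:erg} proves this for the boundary condition \eqref{e:wave}.

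\subsection{Boundary stabilization}
On an interval, the choice $a=1$ brings every solution to rest in finite time. In higher dimensions there is a limit to the rate of decay.

\begin{theorem}\label{t:stab}
Let $(\Omega,a)$ be a room, piecewise smooth if $d=2$. Suppose that the energy of every finite energy solution of \eqref{e:wave} is $O(e^{-2\kappa t})$. Then
$$\kappa\le\gS\le C_d\,\frac{|\pO|}{|\Omega|},$$
where $C_d$ depends only on $d$. One can take $C_2=1$ and $C_3=3/5$.
\end{theorem}

\subsection{General rooms}
Our main result is that Sabine's formula holds on average, whatever the shape of the room.

\begin{theorem}\label{t:mean}
Every room satisfies $\#\Lambda(r)\sim c_\Omega r^d$. If $d\ge3$, or if $d=2$ and the room is piecewise smooth, then
\begin{equation}\label{e:mean}
\lim_{r\to\infty}\big\la\,|\Im\lambda|\,\big\ra_r=\gS .
\end{equation}
\end{theorem}

The dynamics controls the spread about the mean. Let $\mu_L$ be the uniform probability measure on $\Omega\times S^{d-1}$. In a piecewise smooth room $\gamma_\infty:=\lim_{T\to\infty}D_T/T$ exists almost everywhere and has mean $\gS$ (Section \ref{s:bill}). Write $t_\pm:=\max(\pm t,0)$.

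\begin{theorem}\label{t:dist}
In a piecewise smooth room, for every $y\ge0$ and both signs,
$$\limsup_{r\to\infty}\big\la(y-|\Im\lambda|)_\pm\big\ra_r\le\int(y-\gamma_\infty)_\pm\,d\mu_L .$$
In particular, for each $\e>0$ all but $o(r^d)$ elements of $\Lambda(r)$ satisfy $\operatorname{ess\,inf}\gamma_\infty-\e\le|\Im\lambda|\le\operatorname{ess\,sup}\gamma_\infty+\e$.
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item For interior damping, Weyl's law is due to Markus and Matsaev and the mean decay rate was found by Sj\"ostrand; see \cite{Sj}. There the damping is a bounded perturbation of the generator, which is not so for \eqref{e:wave}. A Weyl law for strictly convex transparent obstacles is proved in \cite{CPV}. In physics, \eqref{e:mean} corresponds to the Moldauer--Simonius relation \cite{FS}, and reverberation times of mixing rooms are derived from Weyl type expansions in \cite{Ba}.
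\item For $d\ge3$ the room in Theorem \ref{t:mean} may contain transparent obstacles of any shape. Take the equation $m\,\partial_t^2u=\operatorname{div}(\varkappa\nabla u)$, where $m,\varkappa$ are positive constants on each of finitely many disjoint smooth domains compactly contained in $\Omega$, and equal $1$ elsewhere. The proof uses the interior of $\Omega$ only through \eqref{e:weylH} and \eqref{e:heat}. It therefore applies with $|\Omega|$ replaced by $\int_\Omega(m/\varkappa)^{d/2}dx$.
\item We do not prove \eqref{e:mean} for planar rooms that are merely Lipschitz. We also do not treat transparent obstacles in free space, and we obtain no rate of convergence.
\end{itemize}
\end{remarks}

\subsection{Outline of the proof}
Propagating wave packets and applying Weyl's inequalities shows that not too many modes decay slowly. This idea is taken from \cite{NS,Sc}, where the opposite bound comes from the inverse evolution. Here there is no inverse evolution. The coefficient $\cR$ has zeros wherever $0<a\le1$, and solutions can disappear in finite time, as Majda observed \cite{Ma}. For instance, a plane wave $f(t-x\cdot e)$, $|e|=1$, satisfies the boundary condition exactly wherever $a=\nu\cdot e$. Even one perfectly absorbed wave is a serious matter for a non-selfadjoint problem: deleting one entry of a cyclic permutation matrix makes it nilpotent. So corners, glancing rays and zeros of $\cR$ cannot be discarded merely because they occupy little phase space.

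We use an exact sum rule instead. The numbers $i\lambda/r$ are the zeros of a determinant $f_r$ on the boundary. We regard
$$U_r(z)=\frac{r^{1-d}}{\Re z}\log\Big|\frac{f_r(-z)}{f_r(z)}\Big|$$
as an axially symmetric function on $\R^4$, a classical device \cite{We}. It is superharmonic, and its Riesz measure counts the eigenvalues weighted by their decay rates. An upper bound for a determinant needs only the distribution of singular values. Since a Lipschitz boundary has a tangent plane almost everywhere, this gives $\liminf U_r\ge U$, where $U$ comes from a half-space. Any failure of equality is measured by a nonnegative superharmonic function.

The key point is that $U_r$ can be computed exactly at \emph{zero frequency}, and that $U_r(0)\to U(0)$ when $d\ge3$. The minimum principle then forces $U_r\to U$. This use of zero frequency is in the spirit of Carleman's formula and of the Bode--Fano bounds \cite{Fa}. For $d=2$ the value $U_r(0)$ grows like $\log r$, and we sum the errors over dyadic scales.

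\subsection{Organization of the paper}
Sections \ref{s:prel} and \ref{s:bill} collect standard material. Section \ref{s:model} treats the half-space, and Section \ref{s:trace} compares it with a Lipschitz room. Theorem \ref{t:mean} is proved in Section \ref{s:det}, except for the planar case of \eqref{e:mean}, which occupies Section \ref{s:plane}. Section \ref{s:slow} proves Theorem \ref{t:dist}, and Section \ref{s:app} deduces Theorems \ref{t:erg} and \ref{t:stab}.

\section{Preliminaries}\label{s:prel}

\subsection{The generator and the boundary operator}
We write $\|\cdot\|_q$ for Schatten norms and use the theory of traces and determinants in \cite{Sim}. Let $H\ge0$ be the Neumann Laplacian, also viewed as a map $H^1(\Omega)\to H^1(\Omega)^*$. Its eigenvalues $\mu_k^2$, $\mu_k\ge0$, satisfy
\begin{equation}\label{e:weylH}
\#\{k:\mu_k\le r\}\sim c_\Omega r^d .
\end{equation}
Let $\Gamma u:=a^{1/2}u|_{\pO}$, a compact map $H^1(\Omega)\to L^2(\pO)$. With $\tau=i\lambda$, problem \eqref{e:eig} reads
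$$P(\tau)u=0,\qquad P(\tau):=H+\tau^2-\tau\Gamma^*\Gamma .$$
We list the eigenvalues of this Fredholm pencil as $\tau_j$, with their multiplicities in the sense of Gohberg--Sigal \cite{GS}. The decay rates are the numbers $\Re\tau_j\ge0$.

On $\mathcal H=(H^1(\Omega)/\C)\times L^2(\Omega)$, with squared norm $\|\nabla u\|^2+\|v\|^2$, equation \eqref{e:wave} is solved by the contraction semigroup $e^{-tA}$, where
$$A(u,v)=(-v,\,Hu+\Gamma^*\Gamma v),\qquad \Re\la A(u,v),(u,v)\ra=\|\Gamma v\|^2 .$$
The domain of $A$ is given by $v\in H^1$ and $Hu+\Gamma^*\Gamma v\in L^2$. Its nonzero eigenvalues are the nonzero $\tau_j$, with the same algebraic multiplicities. We have $A^*=JAJ$, where $J(u,v)=(u,-v)$. The generator for $a=0$ is skew-adjoint and is denoted by $A_0$.

On $L^2(\pO)$ define
\begin{equation}\label{e:K}
K(\tau):=\tau\,\Gamma(H+\tau^2)^{-1}\Gamma^* .
\end{equation}
Then $K(-\tau)=-K(\tau)$ and $K(\tau)^*=K(\bar\tau)$. Also $\Re K(\tau)\ge0$ for $\Re\tau>0$, because $\Re(\tau/(s+\tau^2))>0$ for $s\ge0$.

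\subsection{Superharmonic functions}
To $Z=(Z',Z_4)\in\R^3\times\R$ we associate $z=z_1+iz_2:=|Z'|+iZ_4$. This identifies functions and measures on $\{z_1\ge0\}$ with those on $\R^4$ that are invariant under rotations of $Z'$; measures are identified by push-forward. The imaginary axis becomes the line $\cL=\{Z'=0\}$, and
\begin{equation}\label{e:lift}
dZ=4\pi z_1^2\,dz_1dz_2,\qquad \Delta_ZU=z_1^{-1}\Delta_z(z_1U).
\end{equation}
We call $-\Delta_ZU/(8\pi^2)$ the \emph{mass} of a superharmonic function $U$. By \eqref{e:lift} and the formula $(4\pi^2|Z|^2)^{-1}$ for the fundamental solution:
\begin{itemize}
\item if $\Phi$ is harmonic and odd in $z_1$, then $\Phi/z_1$ is harmonic in $Z$;
\item $z_1^{-1}\log|(z+\bar\sigma)/(z-\sigma)|$ has mass $(\Re\sigma)\delta_\sigma$ when $\Re\sigma>0$;
\item $z_1^{-1}$ times the Poisson integral of $b\ge0$ has mass $(2\pi)^{-1}b(z_2)dz_2$ on $\cL$.
\end{itemize}

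The next lemma is classical. See \cite[Chapters 3--5]{AG}, and \cite[Theorem 4.1.9]{Ho} for part (b).

\begin{lemma}\label{l:sh}
\emph{(a)} If $U$ is superharmonic on $\R^4$ with mass $\nu$, then $U(0)$ exceeds the mean of $U$ over $\{|Z|=R\}$ by
$$2\int_{|Z|<R}(|Z|^{-2}-R^{-2})\,d\nu .$$
If $U\ge-M$ on the ball $B_{4R}$ and $U(0)\le M$, then $\nu(B_R)+\|U\|_{L^q(B_R)}\le C_{R,q}M$ for $1\le q<2$.

\emph{(b)} Let $U_n$ be superharmonic on $\R^4$, locally uniformly bounded below, and bounded at $0$. Then a subsequence converges in $L^1_{\rm loc}$ to a superharmonic $U_*$. Along it, $U_*\le\liminf U_n$ everywhere, with equality almost everywhere.

\emph{(c)} The line $\cL$ is polar, so a nonnegative superharmonic function on $\R^4\setminus\cL$ extends to one on $\R^4$. Superharmonic functions that agree almost everywhere agree everywhere.
\end{lemma}

\subsection{The heat kernel}
The kernel $p_t(x,y)$ of $e^{-tH}$ is continuous on $\overline\Omega\times\overline\Omega$, has integral one, and is bounded for $t\ge1$. There is $\theta>0$ such that for $0<t\le1$,
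\begin{equation}\label{e:heat}
\begin{gathered}
0\le p_t(x,y)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)},\qquad |\partial_tp_t(x,y)|\le Ct^{-1-d/2},\\
|p_t(x,y)-p_t(x',y)|\le Ct^{-d/2}\big(|x-x'|/\sqrt t\,\big)^\theta .
\end{gathered}
\end{equation}
See \cite[Chapter 3]{Da} and \cite[Chapter 3]{GSC}.

\section{The billiard flow}\label{s:bill}
Let the room be piecewise smooth, and fix a direction. The lines in that direction which meet a singular point of $\pO$ or a discontinuity of $a$ form a null set, because orthogonal projection is Lipschitz. By Sard's theorem, so do those tangent to the smooth part of $\pO$. Hence the billiard map is defined almost everywhere on $\{(x,\xi):x\in\pO,\ |\xi|<1\}$. It preserves $dS\,d\xi$. By Poincar\'e recurrence, the chord lengths along almost every orbit have infinite sum.

Thus for almost every $\rho$ the trajectory has finitely many reflections in each bounded time interval. All of them are transversal and occur at points where $\pO$ is smooth and $a$ is continuous. We call such $\rho$ \emph{regular}.

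The flow is the suspension of the billiard map under the chord length, and $d\,\omega_d|\Omega|\,d\mu_L=dt\,dS\,d\xi$; see \cite[Chapter 6]{CFS}. Therefore $\int D_T\,d\mu_L=T\gS$. By Birkhoff's theorem,
\begin{equation}\label{e:birk}
D_T/T\to\gamma_\infty\ \text{ almost everywhere and in }L^1,\qquad \int\gamma_\infty\,d\mu_L=\gS .
\end{equation}

\section{The half-space model}\label{s:model}
For functions $g$ on $[0,\infty)$ and $f$ on $\pO\times\R^{d-1}$, put
$$w_g(x,\xi):=\frac{a(x)}\pi\int_\R g(|\xi|^2+\eta^2)\,d\eta,\qquad \cI(f):=\frac1{(2\pi)^{d-1}}\int_{\pO}\int_{\R^{d-1}}f\,d\xi\,dS .$$
In a half-space with constant $a$, the operator $\Gamma g(H)\Gamma^*$ is the Fourier multiplier $w_g$. Define
$$g_z(s):=\frac z{s+z^2},\qquad g_z^\sharp(s):=z\sum_{m=0}^{d-1}\frac{(1-z^2)^m}{(1+s)^{m+1}},\qquad E(w):=\sum_{j=1}^{d-1}\frac{w^j}j .$$
Summing the geometric series and using partial fractions gives
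\begin{equation}\label{e:g}
g_z-g_z^\sharp=g_z\Big(\frac{1-z^2}{1+s}\Big)^d,\qquad |g_z|\le\frac1{|z_1|}.
\end{equation}
Let $k_z:=w_{g_z}=az(|\xi|^2+z^2)^{-1/2}$ and $\ell_z:=w_{g_z^\sharp}$. Then $\ell_z$ is an odd real polynomial in $z$, and
\begin{equation}\label{e:k2}
1-k_z^2=\frac{|\xi|^2+(1-a^2)z^2}{|\xi|^2+z^2}.
\end{equation}
Finally, set
$$F(z):=\cI\big(\log|(1-k_z)e^{E(\ell_z)}|\big)\quad(z_1\ne0),\qquad c_*:=\cI(w_{(1+s)^{-d-1}}),$$
$$N_0:=\cI(1_{\{k_1>1\}})=\frac{\omega_{d-1}}{(2\pi)^{d-1}}\int_{\pO}(a^2-1)_+^{(d-1)/2}dS .$$

\begin{lemma}\label{l:model}
The function $U:=(F(-z)-F(z))/z_1$ extends to a superharmonic function on $\R^4$. Its mass is $\nu'+\nu''$, where
$$\nu'=d\,c_\Omega\gS|z_2|^{d-1}dz_2\ \text{ on }\cL,\qquad \nu''=(d-1)N_0z_1^{d-1}dz_1\ \text{ on }\{z_2=0\}.$$
If $d\ge3$, then $U(0)=4dc_*/(d-2)$.
\end{lemma}

\begin{proof}
We have $U=\cI(U_{x,\xi})$, where
$$z_1U_{x,\xi}(z)=-\log|\varrho(z)|+\Re\big(E(-\ell_z)-E(\ell_z)\big),\qquad \varrho(z):=\frac{1-k_z}{1+k_z}.$$
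The second term contributes a harmonic polynomial to $U_{x,\xi}$.

Fix $\xi\ne0$. On $\{z_1>0\}$ the function $\varrho$ is holomorphic and $|\varrho|\le1$. It has no zero there if $a\le1$, and one simple zero $z_0=|\xi|(a^2-1)^{-1/2}$ if $a>1$. On the axis, $|\varrho(iz_2)|=1$ for $|z_2|<|\xi|$, and $\varrho(iz_2)=\cR(x,\xi/z_2)$ for $|z_2|>|\xi|$. Being algebraic, $\varrho$ has no singular inner factor. So $-\log|\varrho|$ is the Poisson integral of its boundary values plus the Green function of $z_0$. Thus $U_{x,\xi}$ is superharmonic with mass
\begin{equation}\label{e:onech}
\frac1{2\pi}1_{\{|z_2|>|\xi|\}}\log\frac1{|\cR(x,\xi/z_2)|}\,dz_2+1_{\{a>1\}}\,z_0\,\delta_{z_0}.
\end{equation}

Fix $R$. For large $|\xi|$, the function $\log((1-k_z)e^{E(\ell_z)})$ is holomorphic and $O(|\xi|^{-d})$ on $|z|<2R$. Hence $U_{x,\xi}$ is harmonic and $O(|\xi|^{-d})$ on $B_R$. For bounded $\xi$, the functions $U_{x,\xi}$ are uniformly bounded below on $B_R$, and by \eqref{e:k2} they are integrable in $(x,\xi)$ at each point off $\cL$. By the theorems of Fatou and Fubini, $\cI(U_{x,\xi})$ is superharmonic and its mass is the integral of \eqref{e:onech}. Rescaling $\xi$ gives $\nu'+\nu''$.

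Finally $U_{x,\xi}(0)=2\partial_z(k_z-\ell_z)|_{z=0}$, so \eqref{e:g} gives $U(0)=2\cI(w_{s^{-1}(1+s)^{-d}})$. For $d\ge3$, a radial integration by parts shows that
$$\int_{\R^d}|\zeta|^{-2}(1+|\zeta|^2)^{-d}d\zeta=\frac{2d}{d-2}\int_{\R^d}(1+|\zeta|^2)^{-d-1}d\zeta .\qedhere$$
\end{proof}

Take $|\xi|=1$ and evaluate the representation of $-z_1^{-1}\log|\varrho|$ at $z=0$. This gives $a=\frac1{2\pi}\int_{-1}^1\log|\cR(x,t)|^{-1}dt+(a^2-1)_+^{1/2}$. Hence
\begin{equation}\label{e:sab2}
\gS=\frac1{|\Omega|}\int_{\pO}\big(a-(a^2-1)_+^{1/2}\big)\,dS\qquad(d=2).
\end{equation}

\section{Boundary operators in a Lipschitz room}\label{s:trace}
For $r\ge1$ put
$$W_r(g):=r^{-1}\Gamma g(H/r^2)\Gamma^*,\qquad |g|_\sigma:=\sup_{s\ge0}(1+s)^\sigma|g(s)| .$$
Note that $K(rz)=W_r(g_z)$. We show that these operators behave at leading order like the commuting multipliers $w_g$. Heat kernels are used in a similar way on Lipschitz domains in \cite{Br,FL}.

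\begin{lemma}\label{l:schatten}
If $1\le q\le\infty$ and $\sigma>\frac12+\frac{d-1}{2q}$, then
$$\|W_r(g)\|_q\le Cr^{(d-1)/q}|g|_\sigma,\qquad \|w_g\|_{L^q}\le C|g|_\sigma .$$
\end{lemma}

\begin{proof}
Let $\Theta_t=\Gamma e^{-tH}\Gamma^*\ge0$. By \eqref{e:heat}, $\tr\Theta_t\le C(1+t^{-d/2})$, and by Schur's test $\|\Theta_t\|\le C(1+t^{-1/2})$. Thus $\|\Theta_t\|_q\le C(1+t^{-\frac12-\frac{d-1}{2q}})$. The formula $(1+s)^{-\sigma}=c_\sigma\int_0^\infty t^{\sigma-1}e^{-t}e^{-ts}dt$ gives the first bound for $g=(1+s)^{-\sigma}$. Write this operator as $VV^*$ with $V=r^{-1/2}\Gamma(1+H/r^2)^{-\sigma/2}$. In general $W_r(g)=VBV^*$ with $\|B\|\le|g|_\sigma$, and H\"older's inequality applies. The second bound follows from $|w_g|\le C|g|_\sigma(1+|\xi|)^{1-2\sigma}$.
\end{proof}

\begin{lemma}\label{l:trace}
Let $\phi_1,\dots,\phi_m$ be continuous with $|\phi_i|_1<\infty$. Suppose that $m\ge d$, or that $|\phi_i|_d<\infty$ for some $i$. Then
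$$\lim_{r\to\infty}r^{1-d}\tr\big(W_r(\phi_1)\cdots W_r(\phi_m)\big)=\cI(w_{\phi_1}\cdots w_{\phi_m}).$$
\end{lemma}

\begin{proof}
Lemma \ref{l:schatten} allows some $\sigma<1$ when $q\ge d$, and some $\sigma<d$ when $q=1$. By H\"older's inequality, both sides are continuous in these weaker norms, uniformly in $r$. In these norms each $\phi_i$ is a limit of compactly supported functions. It is then a limit of linear combinations of exponentials $e^{-ts}$, $t>0$, by Weierstrass' theorem in the variable $e^{-s}$. So we may assume that $\phi_i(s)=e^{-t_is}$.

For $x\in\pO$ let $p^{r}_t$ be the Neumann heat kernel of $\Omega_r=r(\Omega-x)$, and let $m_r$ be the measure $a(x+y/r)\,dS(y)$ on $\partial\Omega_r$. The normalized trace equals $\int_{\pO}a(x)I_r(x)\,dS(x)$, where
$$I_r(x)=\int p^r_{t_1}(0,y_2)\,p^r_{t_2}(y_2,y_3)\cdots p^r_{t_m}(y_m,0)\,dm_r(y_2)\cdots dm_r(y_m).$$
Balls of radius $R$ have $m_r$-measure at most $CR^{d-1}$. By \eqref{e:heat}, $I_r$ is therefore bounded, and the tails of the integral are uniformly small.

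By the theorems of Rademacher and Lebesgue, for almost every $x$ the domains $\Omega_r$ converge locally to a half-space $\Omega_\infty$, and $m_r$ converges vaguely to $a(x)$ times Lebesgue measure on $\partial\Omega_\infty$. Fix such an $x$. By \eqref{e:heat} the kernels $p^r_t$ are locally equicontinuous up to the boundary for $t>0$. Let $p^\infty_t$ be a subsequential limit and let $y\in\Omega_\infty$. Caccioppoli's inequality bounds $1_{\Omega_r}\nabla p^r_t(\cdot,y)$ in $L^2_{\rm loc}$ for $t>0$. We can thus pass to the limit in the weak formulation, and $p_t^\infty(\cdot,y)$ solves the Neumann heat equation in $\Omega_\infty$. It has integral one and a Gaussian bound, so its initial value is $\delta_y$. By even reflection and uniqueness, $p^\infty_t$ is the Neumann heat kernel of $\Omega_\infty$.

On $\partial\Omega_\infty$ this is the kernel of the multiplier $(\pi t)^{-1/2}e^{-t|\xi|^2}$. Since $w_{e^{-ts}}=a(\pi t)^{-1/2}e^{-t|\xi|^2}$, dominated convergence completes the proof.
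\end{proof}

\section{Analysis of the determinant}\label{s:det}

\subsection{Definition and bounds}
Let $L_r(z):=W_r(g_z^\sharp)$, an odd polynomial in $z$ with self-adjoint coefficients. Write $(1-w)e^{E(w)}=1+w^db(w)$ with $b$ entire. With $K=K(rz)$ and $L=L_r(z)$,
\begin{equation}\label{e:B}
(1-K)e^{E(L)}=1+B,\qquad B:=L^db(L)-(K-L)e^{E(L)} .
\end{equation}
By \eqref{e:g} and Lemma \ref{l:schatten}, for $|z|\le R$ we have
\begin{equation}\label{e:Bnorm}
\|L\|\le C_R,\qquad \|B\|\le C_R/|z_1|,\qquad \|B\|_1\le C_Rr^{d-1}/|z_1| .
\end{equation}
We may therefore define
\begin{equation}\label{e:f}
f_r(z):=\det\big((1-K(rz))e^{E(L_r(z))}\big).
\end{equation}

\begin{lemma}\label{l:div}
The function $f_r$ is meromorphic on $\C$ and $f_r(\bar z)=\overline{f_r(z)}$. Its divisor is
$$\sum_j\delta_{\tau_j/r}-\sum_k\big(\delta_{i\mu_k/r}+\delta_{-i\mu_k/r}\big).$$
\end{lemma}

\begin{proof}
The family $B$ is meromorphic in trace class with principal parts of finite rank, and it consists of real operators when $z$ is real. The order of $f_r$ at a point is the Gohberg--Sigal multiplicity of $1+B$, and this multiplicity is additive under products \cite{GS}. The factor $e^{E(L)}$ contributes nothing. The two Schur complement factorizations of
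$$\begin{pmatrix}H+\tau^2&\tau\Gamma^*\\ \Gamma&1\end{pmatrix}$$
show that the multiplicity of $1-K(\tau)$ is that of $P(\tau)$ minus that of $H+\tau^2$.
\end{proof}

\begin{lemma}\label{l:upper}
For $|z|\le R$ and $z_1\ne0$,
$$\log|f_r(z)|\le C_Rr^{d-1}/|z_1|,\qquad \limsup_{r\to\infty}r^{1-d}\log|f_r(z)|\le F(z).$$
If $z_1<0$, then also $\log|f_r(z)|\ge-C_Rr^{d-1}/|z_1|$, and $r^{1-d}\log|f_r(z)|\to F(z)$.
\end{lemma}

\begin{proof}
The first bound is $\log|\det(1+B)|\le\|B\|_1$. If $z_1<0$, then $\Re(1-K)\ge1$, so $\|(1+B)^{-1}\|\le C_R$. The same bound for $(1+B)^{-1}=1-(1+B)^{-1}B$ gives the lower estimate.

Fix $z$ and let $X=(1+B)^*(1+B)-1$, so that $2\log|f_r(z)|=\tr\log(1+X)$. Let $\varsigma=|(1-k_z)e^{E(\ell_z)}|^2-1$. Expand $X^m$, $m\ge1$, using \eqref{e:B}. Each monomial contains a factor $K-L$ or its adjoint, or else at least $d$ factors $L,L^*$. The series converges in the norm $r^{1-d}\|\cdot\|_1$ uniformly in $r$. So Lemma \ref{l:trace} gives $r^{1-d}\tr X^m\to\cI(\varsigma^m)$.

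Since $X$ is self-adjoint, $\|X\|\le C$ and $\|X\|_1\le Cr^{d-1}$, polynomial approximation yields $r^{1-d}\tr\phi(X)\to\cI(\phi(\varsigma))$ whenever $\phi(t)/t$ is continuous. Take $\phi(t)=\log\max(1+t,\eta)$ and let $\eta\downarrow0$. This proves the bound on the upper limit. For $z_1<0$ both $1+X$ and $1+\varsigma$ are bounded below by a positive constant, so the truncation has no effect for small $\eta$.
\end{proof}

\subsection{The value at zero frequency}
Define
\begin{equation}\label{e:Ur}
U_r:=\frac{r^{1-d}}{z_1}\log\Big|\frac{f_r(-z)}{f_r(z)}\Big|,\qquad \nu_r:=r^{-d}\sum_j(\Re\tau_j)\,\delta_{\tau_j/r}.
\end{equation}

\begin{lemma}\label{l:Ur}
The functions $U_r$ are superharmonic on $\R^4$ with mass $\nu_r$. They are locally bounded below, uniformly in $r\ge1$, and $\liminf U_r\ge U$ off $\cL$. Moreover,
\begin{equation}\label{e:U0}
U_r(0)=r^{2-d}\Big(U_1(0)+4d\int_1^r t^{-2}\tr W_t\big((1+s)^{-d-1}\big)\,dt\Big).
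\end{equation}
Hence $U_r(0)\to U(0)$ if $d\ge3$, and $U_r(0)=O(\log r)$ if $d=2$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:div}, the zeros and poles on the imaginary axis cancel in $f_r(-z)/f_r(z)$. The logarithm of its modulus is thus harmonic near the axis, and it is odd in $z_1$. In $\{z_1>0\}$ the quotient has poles at the $\tau_j/r$ and no zeros. This proves the first claim, and shows that $U_r(0)$ is finite.

Lemma \ref{l:upper} gives $\liminf U_r\ge U$ off $\cL$, and $U_r\ge-C_R|Z'|^{-2}$ on $B_R$. Since $|Z'|^{-2}$ is locally integrable, the mean value inequality on unit balls turns this into a locally uniform lower bound.

The difference $L_r(\tau/r)-L_1(\tau)$ is of trace class, since both terms differ from $K(\tau)$ by trace class operators. Therefore
$$f_r(\tau/r)=f_1(\tau)\exp\tr\big[E(L_r(\tau/r))-E(L_1(\tau))\big].$$
The exponent is a polynomial in $\tau$. If $c(r)$ is its linear coefficient, then $r^{d-2}U_r(0)=U_1(0)-2c(r)$. The coefficient of $\tau$ in $E(L_r(\tau/r))$ is $\Gamma H^{-1}(1-(1+H/r^2)^{-d})\Gamma^*$, whose derivative in $r$ is $-2dr^{-2}W_r((1+s)^{-d-1})$. This proves \eqref{e:U0}. By Lemma \ref{l:trace} the integrand in \eqref{e:U0} is $(c_*+o(1))t^{d-3}$. The last claim now follows from Lemma \ref{l:model}.
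\end{proof}

By Lemma \ref{l:sh}(a), in every dimension and for $r\ge2$,
\begin{equation}\label{e:apriori}
\nu_r(B_R)+\|U_r\|_{L^{7/4}(B_R)}\le C_R\log r .
\end{equation}

\subsection{Weyl's law}
Let $\phi,\chi\in C_c^\infty(\R)$ be even, with $\chi=1$ near $0$. Put $\psi(z)=\chi(z_1)(\phi(z_2)-\frac12z_1^2\phi''(z_2))$. Then $|\Delta\psi|\le C|z_1|$ and $|\psi(z)-\phi(|z|)|\le C|z_1|$. For $z_1>0$ we have $\log|f_r(z)|=\log|f_r(-z)|-r^{d-1}z_1U_r$. So Lemma \ref{l:upper}, \eqref{e:lift} and \eqref{e:apriori} give
$$\int_\C\log|f_r|\,\Delta\psi\,dz_1dz_2=O(r^{d-1}\log r).$$
By \eqref{e:apriori} we also have $\sum_{|\tau_j|<Rr}\Re\tau_j/r=O(r^{d-1}\log r)$. Lemma \ref{l:div} now yields
$$\sum_j\phi(|\tau_j|/r)=2\sum_k\phi(\mu_k/r)+O(r^{d-1}\log r).$$
Again by \eqref{e:apriori}, the interval $[r/2,r]$ contains $O(r^{d-1}\log r)$ of the $\tau_j$, so the real $\tau_j$ are negligible. The others come in conjugate pairs. Approximating $1_{[-1,1]}$ by $\phi$ and using \eqref{e:weylH}, we get $\#\Lambda(r)\sim c_\Omega r^d$.

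\subsection{Overdamped modes}
For $t>0$ let $n(t)$ be the number of eigenvalues of the nonnegative compact operator $K(t)$ that exceed $1$.

\begin{lemma}\label{l:real}
We have $t^{1-d}n(t)\to N_0$. Each interval $[t_1,t_2]\subset(0,\infty)$ contains at least $n(t_2)-n(t_1)$ of the $\tau_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:trace} and polynomial approximation, $t^{1-d}\tr\phi(K(t))\to\cI(\phi(k_1))$ for continuous $\phi$ vanishing near $0$. The set $\{k_1=1\}$ is null, and the first claim follows. The eigenvalues of $K(t)$, in decreasing order, are continuous in $t$. Those with index in $(n(t_1),n(t_2)]$ take the value $1$ somewhere in $[t_1,t_2]$. Finally, $\dim\ker(1-K(t))=\dim\ker P(t)$.
\end{proof}

\subsection{The mean decay rate for $d\ge3$}
Write $\nu_r=\nu_r'+\nu_r''$, where $\nu_r''$ comes from the real $\tau_j$. Take any sequence $r\to\infty$. By Lemmas \ref{l:Ur} and \ref{l:sh}(b), along a subsequence $U_r$ converges in $L^1_{\rm loc}$ to a superharmonic $U_*$ with
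\begin{equation}\label{e:touch}
U_*\ge U\ \text{ almost everywhere},\qquad U_*(0)\le U(0)<\infty .
\end{equation}
The measures $\nu_r$ converge vaguely to the mass $\nu_*$ of $U_*$. We may assume that $\nu_r''$ also converges, to some $\nu_*''\le\nu_*$. By Lemma \ref{l:real},
$$\nu_*''([t_1,t_2])\ge t_1N_0(t_2^{d-1}-t_1^{d-1}).$$
Using short intervals, we conclude that $\nu_*''\ge\nu''$.

Hence $-\Delta(U_*-U)\ge0$ on $\R^4\setminus\cL$. By Lemma \ref{l:sh}(c), there is a nonnegative superharmonic $V$ on $\R^4$ with $U_*=U+V$ almost everywhere, and therefore everywhere. By \eqref{e:touch}, $V(0)=0$. The minimum principle gives $V\equiv0$.

Thus $\nu_*=\nu'+\nu''$. Since $\nu_*''$ is carried by $\{z_2=0\}$, which is null for $\nu'$, we get $\nu_*''=\nu''$ and $\nu_r'\to\nu'$. The limit does not depend on the subsequence, and the unit circle is null for $\nu'$. Therefore
$$2r^{-d}\sum_{\lambda\in\Lambda(r)}|\Im\lambda|=\nu_r'(\{|z|\le1\})\to2c_\Omega\gS .$$
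Together with Weyl's law, this proves \eqref{e:mean} for $d\ge3$.

\section{Planar rooms}\label{s:plane}
In this section $d=2$ and the room is piecewise smooth. We call the endpoints of the arcs \emph{corners}. Put $\alpha':=|\Omega|\gS/\pi$ and $\alpha:=\alpha'+N_0$. By \eqref{e:sab2} and a direct computation of $c_*$,
$$\alpha=\frac1\pi\int_{\pO}a\,dS=4c_* .$$

\subsection{Estimates with a remainder}
Fix $R$. Let $R^{-1}\le|z|\le R$ and $\delta:=\Re z>0$. We write $O_\delta(f)$ for a quantity bounded by $C\delta^{-C}f$. The constant $c>0$ may decrease from line to line.

\begin{lemma}\label{l:quant}
As $r\to\infty$,
$$U_r(z)\ge U(z)-O_\delta(r^{-c}),\quad U_r(0)=2\alpha\log r+O(1),\quad n(r)=N_0r+O(r^{1-c}).$$
\end{lemma}

\begin{proof}
\emph{Step 1: the Green function.} Let $G_z(x,y)$ be the kernel of $(H+r^2z^2)^{-1}$, and let $G_z^0(x,y)=(2\pi)^{-1}\mathrm K_0(rz|x-y|)$ be the free one, with $\mathrm K_0$ the Macdonald function. By \eqref{e:heat}, $G_1(\cdot,y)$ is $O(r^{-1/2})$ in $L^2(\pO)$ and $O(r^{-1})$ in $L^2(\Omega)$. By Lemma \ref{l:schatten} with $a=1$, the kernel $G_z$ defines operators of norm $O_\delta(r^{-3/2})$ from $L^2(\Omega)$ to $L^2(\pO)$, and $O_\delta(r^{-1})$ on $L^2(\pO)$. The resolvent identity then gives
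\begin{equation}\label{e:col}
\sup_{y\in\pO}\|G_z(\cdot,y)\|_{L^2(\pO)}=O_\delta(r^{-1/2}).
\end{equation}

Suppose that $y\in\pO$ is at distance at least $r^{-1/2}$ from the corners. Then $|(x-y)\cdot\nu(x)|\le Cr^{1/2}|x-y|^2$ on $\pO$. Since $|\mathrm K_0'(w)|\le C(1+|w|^{-1})e^{-\Re w}$, the function $q_y(x)=\partial_{\nu(x)}G_z^0(x,y)$ satisfies
$$|q_y(x)|\le Cr^{1/2}(1+r|x-y|)e^{-\delta r|x-y|},\qquad \|q_y\|_{L^2(\pO)}=O_\delta(1).$$
By Green's formula, $(G_z-2G_z^0)(x,y)=-2\int_{\pO}G_z(x,x')q_y(x')\,dS(x')$. Hence
\begin{equation}\label{e:GG0}
(G_z-2G_z^0)(\cdot,y)=\begin{cases}O_\delta(r^{-1})&\text{in }L^2(\pO),\\ O_\delta(r^{-1/2})&\text{uniformly on }\pO.\end{cases}
\end{equation}

\emph{Step 2: traces.} The kernel of $r^{-1}(g_z-g_z^\sharp)(H/r^2)$ is $rz$ times the difference between $G_z$ and its first order Taylor polynomial in $z^2$ at $z=1$. It is continuous, and it is $O_\delta(r)$ on the diagonal by \eqref{e:g} and \eqref{e:heat}. At the points $y$ of Step 1, by \eqref{e:GG0} and Cauchy's estimates, its diagonal value is twice the free one up to $O_\delta(r^{1/2})$. The remaining points have total length $O(r^{-1/2})$. Therefore
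\begin{equation}\label{e:trq}
\tr(K(rz)-L_r(z))=r\,\cI(k_z-\ell_z)+O_\delta(r^{1/2}).
\end{equation}
The same argument gives $\tr W_r((1+s)^{-3})=c_*r+O(r^{1/2})$. With \eqref{e:U0}, this proves the claim about $U_r(0)$.

\emph{Step 3: a normal approximation.} Cover all of $\pO$, except for a set of length $O(r^{-1/2})$, by disjoint arcs $I$ of length $r^{-1/2}$ at distance at least $r^{-1/2}$ from the corners. Pick $x_I\in I$. Let $K^0$ be zero off these arcs, and let it equal $a(x_I)\,rz(r^2z^2-\partial_s^2)^{-1/2}$ on $L^2(I)$, with arclength $s$ and periodic boundary conditions. It has an orthonormal eigenbasis $e_j$. Its eigenvalues on $L^2(I)$ are $k_z(x_I,\xi)$ with $\xi\in2\pi r^{-1/2}\mathbb Z$. Its kernel there is the periodization of $\pi^{-1}a(x_I)\,rz\,\mathrm K_0(rz|s-s'|)$.

The operator $K=K(rz)$ has kernel $rz\,a(x)^{1/2}a(y)^{1/2}G_z(x,y)$. For each $y$, both kernels are $O_\delta(r^{1/2})$ in $L^2(dS(x))$, by \eqref{e:col} and Parseval's identity. Suppose that $y\in I$ is at distance at least $r^{-3/4}$ from the ends of $I$. Then the kernels differ by $O_\delta(r^{1/4})$ in $L^2(dS(x))$. Indeed, \eqref{e:GG0} replaces $G_z$ by $2G_z^0$. The points outside $I$ and the periodic images carry a factor $e^{-c\delta r^{1/4}}$. On $I$ we have $a(x)^{1/2}a(y)^{1/2}=a(x_I)+O(r^{-1/4})$ and $|x-y|=|s-s'|(1+O(r^{-1}))$. The other $y$ have total length $O(r^{-1/4})$. Thus
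\begin{equation}\label{e:HS}
\|K\|_2^2+\|K^0\|_2^2=O_\delta(r),\qquad \|K-K^0\|_2^2=O_\delta(r^{3/4}).
\end{equation}

Take $z=1$. For $t$ near $1$, the number of eigenvalues of $K^0$ above $t$ is $\frac r\pi\int(a^2t^{-2}-1)_+^{1/2}dS+O(r^{3/4})$. At most $Cr^{3/4}\eta^{-2}$ singular values of $K-K^0$ exceed $\eta$. The min-max principle with $t=1\pm\eta$ and $\eta=r^{-1/10}$ proves the claim about $n(r)$.

\emph{Step 4: determinants.} We have $f_r(z)=\det_2(1-K)\,e^{-\tr(K-L_r(z))}$, where $\det_2(1-K)=\det((1-K)e^K)$. By \eqref{e:trq}, it remains to show that
\begin{align}
\log|{\det}_2(1+K)|&=r\,\cI(\log|1+k_z|-\Re k_z)+O_\delta(r^{1-c}),\label{e:d+}\\
\log|{\det}_2(1-K)|&\le r\,\cI(\log|1-k_z|+\Re k_z)+O_\delta(r^{1-c}).\label{e:d-}
\end{align}
The operators $K^t=tK+(1-t)K^0$ have nonnegative real part, and
$$\partial_t\log{\det}_2(1+K^t)=-\tr\big(K^t(1+K^t)^{-1}(K-K^0)\big)=O_\delta(r^{7/8}).$$
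For $K^0$, the left side of \eqref{e:d+} is a Riemann sum of mesh $O(r^{-1/2})$ for the main term. This proves \eqref{e:d+}.

For a unit vector $e$ and $0<\eta\le1$, let
$$\vartheta_e(v)=\tfrac12\log\big(\|e-v\|^2+\eta^2\|v\|^2\big)+\Re\la v,e\ra .$$
Then $\vartheta_e(0)=0$ and $\|\nabla\vartheta_e(v)\|\le C\eta^{-2}\|v\|$. Hadamard's inequality for finite sections of $1-K$, followed by \eqref{e:HS}, gives
$$\log|{\det}_2(1-K)|\le\sum_j\vartheta_{e_j}(Ke_j)\le\sum_j\vartheta_{e_j}(K^0e_j)+O_\delta(\eta^{-2}r^{7/8}).$$
The last sum is again a Riemann sum. Up to $O_\delta(\eta^{-2}r^{1/2})$, it equals the main term in \eqref{e:d-} plus
$$\tfrac r2\,\cI\big(\log(1+\eta^2|k_z|^2|1-k_z|^{-2})\big).$$
This is $O_\delta(r\eta^{1/4})$. For large $\xi$ the integrand is $O(\eta^2\xi^{-2})$. For bounded $\xi$ we use \eqref{e:k2}, the bound $\log(1+t^2)\le Ct^{1/4}$, and the local integrability of $|\xi^2-w|^{-1/4}$, which is uniform in $w\in\C$. Taking $\eta=r^{-1/20}$ proves \eqref{e:d-}.
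\end{proof}

\subsection{Summation over scales}
Let $m=\sum_{\Re\tau_j>0}|\tau_j|^{-2}(\Re\tau_j)\,\delta_{|\tau_j|}$. Write $m=m'+m''$, where $m''$ comes from the real $\tau_j$.

\begin{lemma}\label{l:lower}
For smooth $\phi\ge0$ supported in $[R^{-1},R]$ and $r\ge2$,
\begin{align*}
\int\phi(t/r)\,dm'(t)&\ge\alpha'\int\phi\,\frac{dt}t-C\|\phi\|_{C^2}r^{-c},\\
\int\phi(t/r)\,dm''(t)&\ge N_0\int\phi\,\frac{dt}t-C\|\phi\|_{C^2}r^{-c}.
\end{align*}
\end{lemma}

\begin{proof}
Normalize $\|\phi\|_{C^2}=1$. The second bound follows from Lemmas \ref{l:real} and \ref{l:quant}, applied on intervals of length $r^{1-c/2}$.

For the first, let $\tilde\phi(z)=|z|^{-2}\phi(|z|)$ and $\Psi=\tilde\phi\min(1,\delta/z_1)$ with $\delta>0$ small. Since $\partial_{z_1}\tilde\phi=O(z_1)$, the distribution $-\Delta_z(z_1\Psi)$ is $\tilde\phi$ times arclength on $\{z_1=\delta\}$, plus a compactly supported function of size $O(\delta)$. By \eqref{e:lift},
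$$2\pi\int\Psi\,d(\nu_r-\nu'-\nu'')=\delta\int_{z_1=\delta}\tilde\phi\,(U_r-U)\,dz_2+O(\delta)\int_{B_R}\frac{|U_r-U|}{|Z'|}\,dZ .$$
The first term is at least $-O_\delta(r^{-c})$ by Lemma \ref{l:quant}. The second is $O(\delta\log r)$ by \eqref{e:apriori}, because $|Z'|^{-1}\in L^{7/3}_{\rm loc}$. Moreover $\int\Psi\,d\nu'=\alpha'\int\phi\,dt/t$. Since $\Psi=O(\delta)$ on the real axis,
$$\int\Psi\,d\nu_r\le\int\phi(t/r)\,dm'(t)+C\delta\log r .$$
It remains to take $\delta$ equal to a small negative power of $r$.
\end{proof}

Lemma \ref{l:sh}(a) on the unit ball, with Lemmas \ref{l:Ur} and \ref{l:quant}, gives the sum rule
\begin{equation}\label{e:sumrule}
\int_0^r(1-t^2/r^2)\,dm(t)\le\alpha\log r+C .
\end{equation}
Choose $0\le\chi\in C_c^\infty((1/2,2))$ so that the functions $\chi_n(t)=\chi(2^{-n}t)$, $n\in\mathbb Z$, sum to one. Let $d\tilde m=dm-\alpha\,dt/t$ and $\e_n=\int\chi_n\,d\tilde m$. For $r=2^N$, \eqref{e:sumrule} implies
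$$\sum_{n=1}^{N-2}\Big(\frac{\e_n}2+\int\chi_n(t)\Big(\frac12-\frac{t^2}{r^2}\Big)d\tilde m(t)\Big)\le C .$$
By Lemma \ref{l:lower}, each integral and each $\e_n$ is at least $-C2^{-cn}$. Hence $\sum_{n\ge1}|\e_n|<\infty$, and $\e_n\to0$.

Let $\phi\in C_c^\infty((0,\infty))$ with $0\le\phi\le1$. Then $\phi(t/r)$ is dominated by a sum of a bounded number of $\chi_n$ with $2^n\asymp r$. Applying Lemma \ref{l:lower} to the difference gives $\int\phi(t/r)\,d\tilde m\le o(1)$. Both bounds in that lemma are therefore asymptotic equalities, and
$$\int\phi(t/r)\,dm'(t)\to\alpha'\int\phi\,\frac{dt}t .$$
Since $m$ is bounded on dyadic intervals, it follows that
$$2r^{-2}\sum_{\lambda\in\Lambda(r)}|\Im\lambda|=r^{-2}\int_{(0,r]}t^2\,dm'(t)\to\frac{\alpha'}2=2c_\Omega\gS .$$
This completes the proof of Theorem \ref{t:mean}.

\section{Analysis of slowly decaying modes}\label{s:slow}
Here the room is piecewise smooth and $d\ge2$. Fix $T,y,\e>0$, and put $h=1/r$ and $Q=e^{-TA^*}e^{-TA}$. Let $\Pi$ be the spectral projection of $A_0$ for the eigenvalues $i\mu$ with $-\e r\le\mu\le(1+\e)r$. By \eqref{e:weylH},
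\begin{equation}\label{e:rank}
\tr\Pi=c_\Omega r^d\big((1+\e)^d+\e^d+o(1)\big).
\end{equation}

\subsection{Frequency localization}
Let $\mathcal V$ be the sum of the generalized eigenspaces of $A$ for the $\tau=i\lambda$ with $\lambda\in\Lambda(r)$ and $|\Im\lambda|<y$. Then $\dim\mathcal V=O(r^d)$. Choose an orthonormal basis $e_j$ of $\mathcal V$ in which $A|_{\mathcal V}$ is triangular, and index its diagonal entries as $\tau_j$.

\begin{lemma}\label{l:schur}
Uniformly in $j$, $\|(1-\Pi)e_j\|=O(r^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\mathcal C=1-2r(A+r)^{-1}$ and $\mathcal C_0=1-2r(A_0+r)^{-1}$. For a unit vector $e$, put $(u,v)=(A+r)^{-1}e$. Then $1-\|\mathcal Ce\|^2=4r\|\Gamma v\|^2$. The difference $(u,v)-(A_0+r)^{-1}e$ equals $(v'/r,v')$, where $(H+r^2)v'=-r\Gamma^*\Gamma v$. Its squared norm is $r^{-1}\la K(r)\Gamma v,\Gamma v\ra$. Hence
$$\|(\mathcal C-\mathcal C_0)e\|^2\le\|K(r)\|\,(1-\|\mathcal Ce\|^2),$$
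and $\|K(r)\|\le C$ by Lemma \ref{l:schatten}.

The number $c_j=\la\mathcal Ce_j,e_j\ra=(\tau_j-r)/(\tau_j+r)$ satisfies $1-|c_j|^2\le4y/r$. Since $|c_j|\le\|\mathcal Ce_j\|\le1$, both $1-\|\mathcal Ce_j\|^2$ and $\|(\mathcal C-c_j)e_j\|^2$ are at most $4y/r$. Thus $\|(\mathcal C_0-c_j)e_j\|=O(r^{-1/2})$. The spectrum of the unitary operator $\mathcal C_0$ on $\ker\Pi$ stays at distance at least $c(\e)>0$ from $c_j$.
\end{proof}

\subsection{Wave packets}
Let $\cK\subset\Omega\times\{0<|\zeta|<1\}$ be compact. Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal $1$ near its projection to $\Omega$. For $\rho=(x_0,\zeta)\in\cK$, define
$$\psi_\rho(x)=(\pi h)^{-d/4}e^{\frac ih\zeta\cdot(x-x_0)-\frac1{2h}|x-x_0|^2},\qquad \Phi_\rho=\tfrac1{\sqrt2}\big(ih|\zeta|^{-1}\chi\psi_\rho,\ \chi\psi_\rho\big)\in\mathcal H .$$
Then $\|\Phi_\rho\|\to1$ and $(hA_0-i|\zeta|)\Phi_\rho=O(h^{1/2})$, so $(1-\Pi)\Phi_\rho\to0$. The map $f\mapsto(2\pi h)^{-d/2}\la f,\psi_\rho\ra$ is an isometry from $L^2(\R^d)$ to $L^2(\R^{2d})$. With $(x-x_0)\psi_\rho$ in place of $\psi_\rho$, its norm is $O(h^{1/2})$. Applying this to $\chi\nabla u$ and $\chi v$ for $(u,v)\in\mathcal H$, we find
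\begin{equation}\label{e:bessel}
0\le M:=(2\pi h)^{-d}\int_\cK\la\,\cdot\,,\Phi_\rho\ra\Phi_\rho\,d\rho\le1+Ch^{1/2}.
\end{equation}
We write $D_T(\rho)$ for $D_T(x_0,\zeta/|\zeta|)$.

\begin{lemma}\label{l:beam}
For almost every $\rho\in\cK$, $\ \|Q\Phi_\rho-e^{-2D_T(\rho)}\Phi_\rho\|\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
We may assume that the trajectory is regular, with reflections at times $0<t_1<\dots<t_n<T$ and none at $T$. Let $\cR_k=\cR(x_k,\xi_k)$ and $\sigma_k=\sqrt{1-|\xi_k|^2}$.

We use Ralston's Gaussian beams for the Neumann condition \cite[Section 2]{Ra}. These are smooth functions $u_k=h^{1-d/4}e^{i\varphi_k/h}b_k(t,x;h)$, $0\le k\le n$, supported in arbitrarily thin space-time tubes around the segments of the trajectory. The imaginary part of $\varphi_k$ is comparable to the squared distance from the ray. They have bounded energy, $\|(\partial_t^2-\Delta)u_k\|_{L^2(\Omega)}\to0$ uniformly in $t$, and the Cauchy data of $u_0$ at $t=0$ are $\Phi_\rho+o(1)$.

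At $(t_k,x_k)$ the phases $\varphi_{k-1},\varphi_k$ agree to high order along $\R\times\pO$ and have opposite normal derivatives. The leading amplitudes agree at that point, and $\partial_\nu(u_{k-1}+u_k)$ is $O(h^N)$ in $C^N$ nearby, with $N$ as large as we wish. After a negligible correction of $u_k$, we therefore have on $\R\times\pO$ near $(t_k,x_k)$
\begin{equation}\label{e:match}
\partial_\nu u_k=-\partial_\nu u_{k-1},\quad \partial_tu_k=\partial_tu_{k-1}+o(1),\quad \partial_\nu u_{k-1}=-\sigma_k\partial_tu_{k-1}+o(1).
\end{equation}
The errors are in $L^2(\R\times\pO)$. In that space $\partial_tu_{k-1}$ is bounded and concentrates at $(t_k,x_k)$.

Let $u=\sum_k\cR_1\cdots\cR_k\,u_k$ and $g=(\partial_\nu+a\partial_t)u$. Near $(t_k,x_k)$, the function $g$ is a constant multiple of
\begin{equation}\label{e:resid}
(1-\cR_k)\partial_\nu u_{k-1}+a\,(\partial_tu_{k-1}+\cR_k\partial_tu_k).
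\end{equation}
If $a(x_k)>0$, this is $o(1)$ in $L^2$, by \eqref{e:match}, the continuity of $a$ at $x_k$, and the identity $(1-\cR_k)\sigma_k=(1+\cR_k)a(x_k)$. In this case $a$ is bounded below on its support, provided the tubes are thin. If $a(x_k)=0$, then $\cR_k=1$, and \eqref{e:resid} is $a$ times a function that is bounded in $L^2$ and concentrates at $(t_k,x_k)$. In both cases $g=a^{1/2}g'$ with $\|g'\|_{L^2}\to0$.

Let $Y(t)$ be the difference between the Cauchy data of $u$ and those of the exact solution with the same initial data. The dissipation absorbs the boundary term in the energy identity, and we get
$$\partial_t\|Y\|^2\le2\|(\partial_t^2-\Delta)u\|\,\|Y\|+\|g'(t)\|^2_{L^2(\pO)} .$$
So $Y(T)\to0$. If $\Phi'$ denotes the Cauchy data of $u_n$ at time $T$, this reads
$$e^{-TA}\Phi_\rho=\cR_1\cdots\cR_n\,\Phi'+o(1).$$
The same argument applies to $\sum_k\cR_{k+1}\cdots\cR_n\,u_k(T-t)$ and gives
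$$e^{-TA}J\Phi'=\cR_1\cdots\cR_n\,J\Phi_\rho+o(1).$$
Since $e^{-TA^*}=Je^{-TA}J$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:dist}}
Let $\phi(s)=(y+T^{-1}\log s)_+$ for $0\le s\le1$. This function is nondecreasing and Lipschitz, $0\le\phi\le y$, and $\phi(e^t)$ is convex. Let $\Pi_{\mathcal V}$ be the orthogonal projection onto $\mathcal V$, and write $s_j$ for singular values. Weyl's inequality \cite[Chapter 1]{Sim} for $e^{-TA}|_{\mathcal V}$ gives
$$\sum_{\lambda\in\Lambda(r)}(y-|\Im\lambda|)_+\le\sum_j\phi\big(s_j(e^{-TA}\Pi_{\mathcal V})\big).$$
By Lemma \ref{l:schur}, $\|(1-\Pi)\Pi_{\mathcal V}\|_1=O(r^{d-1/2})$. Also $s_j(e^{-TA}\Pi\Pi_{\mathcal V})\le s_j(e^{-TA}\Pi)$. So the right side is at most $\tr X+O(r^{d-1/2})$, where $X=\phi((\Pi Q\Pi)^{1/2})$. Since $0\le X\le y\Pi$, \eqref{e:bessel} implies
$$\tr X\le\tr(XM)+y\tr\big(\Pi(1+Ch^{1/2}-M)\big).$$
By Lemma \ref{l:beam}, $\la X\Phi_\rho,\Phi_\rho\ra\to(y-D_T(\rho)/T)_+$ almost everywhere. By dominated convergence,
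$$(2\pi h)^d\tr(XM)\to\int_\cK(y-D_T/T)_+\,d\rho,\qquad (2\pi h)^d\tr(\Pi M)\to|\cK| .$$
Now use \eqref{e:rank}, let $\cK$ exhaust $\Omega\times\{0<|\zeta|<1\}$, and let $\e\to0$. With Weyl's law, this gives
$$\limsup_{r\to\infty}\big\la(y-|\Im\lambda|)_+\big\ra_r\le\int(y-D_T/T)_+\,d\mu_L .$$
Letting $T\to\infty$ and using \eqref{e:birk} proves the inequality with the sign $+$, which is trivial for $y=0$.

The inequality with the sign $-$ follows from the identity $(y-t)_-=(y-t)_+-y+t$, because the two means agree by \eqref{e:mean} and \eqref{e:birk}. For the last assertion, take $y=\operatorname{ess\,inf}\gamma_\infty$ with the sign $+$, and $y=\operatorname{ess\,sup}\gamma_\infty$, if it is finite, with the sign $-$. Then apply Markov's inequality. \qed

\section{Application to ergodic rooms and to boundary stabilization}\label{s:app}

\begin{proof}[Proof of Theorem \ref{t:erg}]
Weyl's law is part of Theorem \ref{t:mean}. By ergodicity, $\gamma_\infty=\gS$ almost everywhere. Add the two inequalities of Theorem \ref{t:dist} with $y=\gS$.
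\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}]
Every $\lambda\in\Lambda(r)$ has $|\Im\lambda|\ge\kappa$, so $\kappa\le\gS$ by \eqref{e:mean}. The inner integral in \eqref{e:sabine} is a continuous function of $a(x)$ that tends to zero at infinity, so it is bounded. For $d=2$, \eqref{e:sab2} gives $C_2=1$. For $d=3$, direct integration gives
$$\gS=\frac1{|\Omega|}\int_{\pO}\Big(\frac a2+\frac{1-a^2}4\log\Big|\frac{1+a}{1-a}\Big|\Big)dS .$$
The integrand is largest at the root $a_*\in(0,1)$ of $a\operatorname{artanh}a=1$, where it equals $1/(2a_*)$. Since $\frac5{12}\log11<1$, we have $a_*>5/6$, and so $1/(2a_*)<3/5$.
\end{proof}

\appendix
\section{List of notation}
\begin{itemize}
\item[-] $\cR$, $D_T$, $\gS$: reflection coefficient, loss along a ray, Sabine's constant; \eqref{e:DT}, \eqref{e:sabine}
\item[-] $\gamma_\infty$: decay rate of a ray; \eqref{e:birk}
\item[-] $H$, $\Gamma$, $A$, $\tau_j$, $K(\tau)$, $\cL$: Section \ref{s:prel}
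\item[-] $w_g$, $\cI$, $k_z$, $\ell_z$, $F$, $U$, $\nu'$, $\nu''$, $N_0$, $c_*$: the half-space model; Section \ref{s:model}
\item[-] $W_r(g)$: boundary operators; Section \ref{s:trace}
\item[-] $f_r$, $U_r$, $\nu_r$: the determinant, its potential and its mass; \eqref{e:f}, \eqref{e:Ur}
\end{itemize}

\end{document}
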